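\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\ep}{\epsilon}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\title[An exact wave trace formula on an ESCS]{An exact wave trace formula on Euclidean surfaces with conical singularities}
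\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an exact formula for the wave trace of a closed oriented Euclidean surface with conical singularities. It holds for all $t>0$ and is a locally finite sum over cylinders and closed diffractive geodesics, with any number of diffractions, geometric or not. The term of a geodesic of length $L$ has a convergent expansion in half-integer powers of $t-L$, and we compute its leading coefficient. This extends the result of Ford, Hassell and Hillairet \cite{FHH}, who found the leading singularity for an isolated orbit with two geometric diffractions. As an application, we prove isospectral compactness for surfaces whose cone angles exceed $2\pi$.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

This article concerns the wave trace of a Euclidean surface with conical singularities (ESCS). Ford, Hassell and Hillairet \cite{FHH} found the leading singularity of $\Tr e^{-it\sqrt\Delta}$ produced by an isolated periodic orbit with two geometric diffractions. We compute the whole trace, with no smooth remainder, as a sum over all closed geodesics. Every singularity can be read off from this sum. For instance, take an isolated orbit of length $L$ with three geometric diffractions, at cone points whose angles do not divide $2\pi$. If its legs have lengths $\ell_1,\ell_2,\ell_3$, and the first leg joins the two cone points that are passed on the same side, then its leading singularity is
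\begin{equation}\label{eq:three}
\frac{\sqrt{\ell_2(L-\ell_2)}+\sqrt{\ell_3(L-\ell_3)}-\sqrt{\ell_1(L-\ell_1)}}{8i\pi^2}\,(t-L-i0)^{-1}.
\end{equation}

\subsection{Background}
On a smooth closed manifold, a nondegenerate closed geodesic contributes an asymptotic series to the wave trace \cite{DG}. Identities without remainder, such as those of Poisson and Selberg, usually come from the method of images. This method fails on a general ESCS, because a wave that reaches a cone point is radiated in every direction \cite{Som,CT}. Two of these directions are limits of rays that miss the cone point. Diffraction in those directions is called \emph{geometric}. It is the difficult case, since the diffraction coefficient is infinite there.

The Poisson relation on conic manifolds is due to Wunsch \cite{Wun}. On an ESCS, Hillairet \cite{Hil} computed the leading singularity for cylinders and for closed geodesics with at most one geometric diffraction. Ford and Wunsch \cite{FW} treated general conic manifolds in the absence of geometric diffraction. The closest work to ours is \cite{FHH}, where the propagator after one or two geometric diffractions is identified as a Melrose--Uhlmann distribution. That paper announces sequels on arbitrary closed orbits and on isospectral compactness. To our knowledge they have not appeared.

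Several ideas used here come from mathematical physics. Exact series over broken paths were introduced by \v S\v tov\'\i\v cek \cite{Sto} for two Aharonov--Bohm fluxes, and extended to polygonal reflectors by Hannay and Thain \cite{HT}. Theorem~\ref{thm:res} below is a version of their series, and the idea of it is theirs. Giraud, Thain and Hannay \cite{GTH} reduced the trace of such a series to closed broken paths in the case of the twice punctured plane. Bogomolny, Pavloff and Schmit \cite{BPS} used a Kirchhoff approximation to predict the leading terms for several kinds of geometrically diffractive orbits, including the iterated boundary of a cylinder.

\subsection{Geodesics on an ESCS}
Throughout, $X$ is a closed, connected, oriented ESCS of area $|X|$. Its set $\cP$ of cone points is finite and nonempty, $\alpha_p>0$ is the angle at $p$, and $X^\circ=X\setminus\cP$. We write $r(x)$ for the distance from $x$ to $\cP$. The operator $\Delta\ge0$ is the Friedrichs Laplacian, with eigenvalues $\lambda_j^2$.

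A \emph{segment} is a straight path of positive length whose interior avoids $\cP$. It is a \emph{saddle connection} if both ends are in $\cP$. A \emph{geodesic} $\gamma$ from $y\in X^\circ$ to $x\in X^\circ$ is a concatenation of $N+1\ge1$ segments, its \emph{legs}, joined at cone points $p_1,\dots,p_N$, its \emph{vertices}. The legs have lengths $\ell_0,\dots,\ell_N$, with sum $|\gamma|$. If $y=x$ we call $\gamma$ a \emph{loop}.

Put $\alpha_j=\alpha_{p_j}$. The \emph{diffraction angle} $\theta_j\in\RR/\alpha_j\ZZ$ is measured counterclockwise from the incoming leg to the outgoing leg, that is, on the right of $\gamma$. We call the right side $+$ and the left side $-$. The vertex $p_j$ is \emph{open on side} $\ep$ if $\theta_j\equiv\ep\pi \pmod{\alpha_j}$. We set $o_j^\ep=1$ in that case and $o_j^\ep=0$ otherwise. A diffraction is geometric if the vertex is open on at least one side.

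A \emph{closed diffractive geodesic} $\gamma$ is a cyclic concatenation of $N\ge1$ oriented saddle connections, taken up to cyclic permutation. Here $\ell_j$ is the length of the leg from $p_j$ to $p_{j+1}$, and $m_\gamma$ is the number of times $\gamma$ covers its primitive geodesic. We put $o_\gamma^\ep=\prod_jo_j^\ep$.

Closed geodesics that avoid $\cP$ are called \emph{regular}. They too are oriented and need not be primitive. They come in maximal parallel families $\cC$, called \emph{cylinders}. We write $L_\cC$ for their common length and $|\cC|$ for the width times the primitive length. A closed diffractive geodesic $\gamma$ bounds a cylinder on side $\ep$ exactly when $o_\gamma^\ep=1$.

\subsection{The diffraction operator of a cone}
The scattering matrix of the cone of angle $\alpha$, normalized as in \cite{FHH}, is
\[
S_\alpha(\theta)=\frac1{2\alpha}\Big[\cot\frac{\pi(\theta-\pi)}\alpha-\cot\frac{\pi(\theta+\pi)}\alpha\Big].
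\]
We replace it by an operator on $L^2(\RR_s)$ that stays bounded at the geometric angles. A function $\mu(\xi)$ will also denote the Fourier multiplier with kernel $(2\pi)^{-1}\int e^{-i(s-s')\xi}\mu(\xi)\,d\xi$. Define
\begin{equation}\label{eq:D}
D_\alpha(\theta)=\frac{e^{-a\xi}-e^{-b\xi}}{1-e^{-\alpha\xi}},\qquad
\begin{aligned}
a&\in[0,\alpha), & a&\equiv\theta-\pi \pmod\alpha,\\
b&\in(0,\alpha], & b&\equiv\theta+\pi \pmod\alpha.
\end{aligned}
\end{equation}
For $\kappa>0$, let $E(\ell)$ be multiplication by $e^{-\kappa\ell\cosh s}$. Writing $D_j=D_{\alpha_j}(\theta_j)$, we associate with a geodesic from $y$ to $x$ the operator
\[
A_\gamma=E(\ell_N)D_N\cdots E(\ell_1)D_1E(\ell_0).
\]
With a closed diffractive geodesic of length $L$ we associate the number
\begin{equation}\label{eq:Z}
Z_\gamma(\kappa)=\Tr\Big[E(\ell_N)D_N\cdots E(\ell_1)D_1-E(L)\big(o_\gamma^+\Pi_++o_\gamma^-\Pi_-\big)\Big],
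\end{equation}
where $\Pi_\pm=(1+e^{\mp2\pi\xi})^{-1}$. This is well defined by Lemma~\ref{lem:tr0}. The subtracted term is present only if $\gamma$ bounds a cylinder. If no diffraction is geometric, then, with $s_0=s_N$,
\[
Z_\gamma(\kappa)=\int_{\RR^N}\prod_{j=1}^NS_{\alpha_j}\big(\theta_j+i(s_j-s_{j-1})\big)\,e^{-\kappa\ell_j\cosh s_j}\,ds.
\]

\subsection{Main results}
We begin with the kernel $G_\kappa$ of $(\Delta+\kappa^2)^{-1}$, which is the Laplace transform of the sine propagator.

\begin{theorem}\label{thm:res}
There is $\kappa_0$ such that, for $\kappa>\kappa_0$ and distinct $x,y\in X^\circ$,
\[
G_\kappa(x,y)=\frac1{4\pi}\sum_\gamma\int_\RR(A_\gamma1)(s)\,ds.
\]
The sum is over all geodesics from $y$ to $x$, and it converges absolutely.
\end{theorem}

The principal result of the paper is the following trace formula.

\begin{theorem}\label{thm:trace}
Let $z_\gamma(t)$ be the inverse Laplace transform of $Z_\gamma(\kappa)$. As distributions on $t>0$,
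\begin{multline}\label{eq:trace}
\Tr\cos(t\sqrt\Delta)=-\frac{|X|}{2\pi t^2}+\frac1{12}\sum_{p\in\cP}\Big(\frac{2\pi}{\alpha_p}-\frac{\alpha_p}{2\pi}\Big)\\
+\sum_\cC\frac{|\cC|}{2\pi}\,\partial_t\,(t^2-L_\cC^2)_+^{-1/2}+\sum_\gamma\frac{t\,z_\gamma(t)}{2m_\gamma}.
\end{multline}
The sums are over all cylinders and all closed diffractive geodesics. On each bounded interval only finitely many terms are nonzero.
\end{theorem}

To describe $z_\gamma$, parametrize $\gamma$ by arclength, and let $n$ be the number of its \emph{non-geometric} diffractions. Let $I_\pm$ be the set of times at which $\gamma$ meets a vertex that is open on side $\pm$ only. If $n\ge1$, the non-geometric vertices cut $\gamma$ into arcs of lengths $\Lambda_1,\dots,\Lambda_n$, and we let $\beta$ consist of independent standard Brownian bridges on these arcs. If $n=0$, we let $\beta$ be a standard Brownian bridge on $[0,L]$.

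\begin{theorem}\label{thm:sing}
For every closed diffractive geodesic $\gamma$ of length $L$, the function $Z_\gamma$ is the Laplace transform of a tempered distribution
\begin{equation}\label{eq:z}
z_\gamma(t)=c_\gamma\frac{(t-L)_+^{n/2-1}}{\Gamma(n/2)}+(t-L)_+^{(n-1)/2}f_\gamma\big(\sqrt{t-L}\big),
\end{equation}
where $f_\gamma$ is real analytic on $\RR$. For $n=0$ the first term means $c_\gamma\delta(t-L)$. The coefficient $c_\gamma$ is given as follows.
\begin{enumerate}
\item[(a)] If $n\ge1$, then
\[
c_\gamma=\mathbb P\big(\beta>0\text{ on }I_+,\ \beta<0\text{ on }I_-\big)\prod_{k=1}^n\sqrt{\frac{2\pi}{\Lambda_k}}\ \prod_{\theta_j\text{ non-geometric}}S_{\alpha_j}(\theta_j).
\]
\item[(b)] If $n=0$ and $\gamma$ bounds no cylinder, then
\[
c_\gamma=(2\pi L)^{-1/2}\,\EE\Big(\min_{I_+}\beta-\max_{I_-}\beta\Big)_+>0.
\]
\item[(c)] If $\gamma$ bounds a cylinder on exactly one side $\ep$, then
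\[
c_\gamma=-(2\pi L)^{-1/2}\,\EE\max_{I_\ep}\beta.
\]
If it bounds a cylinder on both sides, then $z_\gamma=0$.
\end{enumerate}
\end{theorem}

Thus geometric diffractions never weaken the singularity of an isolated orbit. Up to a constant, the half-wave trace is twice the negative-frequency part of the cosine trace. The singularity that $\gamma$ contributes to $\Tr e^{-it\sqrt\Delta}$ is therefore
\[
\frac L{2\pi m_\gamma}\int_1^\infty e^{-i\omega(t-L)}\sigma(\omega)\,d\omega,\qquad
\sigma\sim e^{i\pi n/4}c_\gamma\,\omega^{-n/2}+\sum_{k\ge1}\sigma_k\,\omega^{-(n+k)/2}.
\]

\begin{example}
The increment of $\beta$ along a leg of length $\ell$ has variance $\ell(L-\ell)/L$ when $n=0$. For two vertices at distance $b$, case (b) gives $c_\gamma=\sqrt{b(L-b)}/(2\pi L)$. The leading singularity is then $(4i\pi^2)^{-1}\sqrt{b(L-b)}\,(t-L-i0)^{-1}$, which is formula (0.1) of \cite{FHH}.

For three vertices, write $(\min(\beta_1,\beta_2)-\beta_3)_+=\min(\beta_1,\beta_2)-\min(\beta_1,\beta_2,\beta_3)$. The range of three numbers is half the sum of their mutual distances, and \eqref{eq:three} follows.

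For $N$ equally spaced vertices in case (c), Kac's formula $\EE\max(0,Y_1,\dots,Y_N)=\sum_q\EE(Y_q)_+/q$ for partial sums of exchangeable variables \cite{Kac} gives $c_\gamma=-\frac1{4\pi}\sum_{q=1}^{N-1}(q(N-q))^{-1/2}$. This is the value predicted in \cite[(17)]{BPS}.
\end{example}

The next statements need no genericity assumption on the lengths.

\begin{corollary}\label{cor:sing}
\begin{enumerate}
\item[(i)] The wave trace is real analytic near every $t>0$ near which it is smooth.
\item[(ii)] It is singular at the length of every closed geodesic that has no non-geometric diffraction.
\item[(iii)] If the cosine traces of two such surfaces differ by a smooth function on $(0,\infty)$, then the surfaces are isospectral.
\end{enumerate}
\end{corollary}

Finally, let $\mathcal M$ be the class of surfaces as above in which every cone angle exceeds $2\pi$. It contains all translation surfaces of genus at least two. We obtain an analogue of the compactness theorem of Osgood, Phillips and Sarnak \cite{OPS}. No bound on the genus, the angles or the number of cone points is assumed.

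\begin{theorem}\label{thm:compact}
For $X\in\mathcal M$, the first positive singularity of the wave trace is at the length of the shortest closed geodesic, regular or diffractive. Every isospectral sequence in $\mathcal M$ has a subsequence $X_k$ admitting homeomorphisms $X_\infty\to X_k$ with bi-Lipschitz constants tending to $1$, where $X_\infty\in\mathcal M$ has the same spectrum.
\end{theorem}

\begin{remark}
Terms with $n\ge1$ can have either sign, and we do not claim that every diffractive length is singular. For the double of a polygon, \eqref{eq:trace} gives the sum of the Dirichlet and Neumann traces. We do not separate the two.
\end{remark}

\subsection{Organisation of the paper}
Section~\ref{sec:ops} contains the facts we need about the operators $D_\alpha(\theta)$. In Section~\ref{sec:res} we prove Theorem~\ref{thm:res} by showing that the discontinuities of the terms cancel, however many cone points are aligned. Theorem~\ref{thm:sing} is proved in Section~\ref{sec:sing}.

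In Section~\ref{sec:trace} we take the trace. In the spirit of the Rellich identity, we write the diagonal of the resolvent as the divergence of a vector field. This field jumps only across saddle connections, and its jumps add up to the last sum in \eqref{eq:trace}. Section~\ref{sec:inv} contains the applications, and Appendix~\ref{app} counts geodesics.

\section{Diffraction operators and regularized traces}\label{sec:ops}

A multiplier, or a family of multipliers, has \emph{type} $\ep$ if $|\mu(\xi)|\le C\min(1,e^{c\ep\xi})$, with $C,c>0$ uniform over the family. For instance $\Pi_\pm$ has type $\pm$, and $\Pi_++\Pi_-=1$. Bounded pointwise convergence of multipliers implies strong convergence of the operators and of their adjoints.

\begin{lemma}\label{lem:D}
Fix $\alpha$, and let $o^\ep$ be $1$ if $\theta\equiv\ep\pi$ and $0$ otherwise.
\begin{enumerate}
\item[(i)] $\|D_\alpha(\theta)\|\le1$, and $e^{\eta s}D_\alpha(\theta)e^{-\eta s}$ is bounded uniformly in $\theta$ and in $|\eta|\le\pi/\alpha$.
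\item[(ii)] The multiplier $D_\alpha(\theta)-o^\ep$ and its derivatives decay exponentially as $\ep\xi\to+\infty$. If $o^+=o^-=1$, then $D_\alpha(\theta)=1$.
\item[(iii)] For non-geometric $\theta$, the kernel of $D_\alpha(\theta)$ is $S_\alpha(\theta+i(s-s'))$, and $\partial_\theta D_\alpha=-i\partial_sD_\alpha=-iD_\alpha\partial_s$.
\item[(iv)] For fixed $\theta$, the family $D_\alpha(\theta-\ep\tau)$, with $\tau>0$ small, has type $-\ep$. It tends pointwise to $D_\alpha(\theta)-o^\ep$ as $\tau\downarrow0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $a,b\in[0,\alpha]$, the function \eqref{eq:D} is at most $1$ in modulus on $\RR$. It is holomorphic and uniformly bounded for $|\operatorname{Im}\xi|\le\pi/\alpha$. This gives (i). For (ii), note that $o^+=1$ exactly when $a=0$, and $o^-=1$ exactly when $b=\alpha$. Part (iii) follows from
\[
\mathrm{p.v.}\int_\RR\frac{e^{-z\xi}}{1-e^{-\alpha\xi}}\,d\xi=\frac\pi\alpha\cot\frac{\pi z}\alpha,\qquad0<\operatorname{Re}z<\alpha.
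\]
For (iv), let $\ep=+$. Replacing $\theta$ by $\theta-\tau$ decreases $a$ and $b$ by $\tau$, except that $a=0$ becomes $\alpha-\tau$. Both stay bounded away from $0$, which gives type $-$. Changing $a$ from $0$ to $\alpha$ subtracts $1$ from \eqref{eq:D}. The case $\ep=-$ is symmetric.
\end{proof}

We write $\cS$ for the Schwartz space. An operator with kernel in $\cS(\RR^2)$ is trace class, with trace norm bounded by a seminorm of the kernel.

\begin{lemma}\label{lem:tc}
Let $F\in\cS(\RR)$ act by multiplication.
\begin{enumerate}
\item[(i)] If $\mu'\in\cS$, then $[\mu,F]$ has a kernel in $\cS(\RR^2)$ that depends continuously on $F$. On the diagonal this kernel is $F'$ times a constant depending only on $\mu$.
\item[(ii)] If $\mu_1,\mu_2$ range over families of opposite types, the trace norm of $\mu_1F\mu_2$ is bounded by a fixed seminorm of $F$. If moreover $\mu_1,\mu_2$ converge pointwise and $F$ converges in $\cS$, then $\mu_1F\mu_2$ converges in trace norm.
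\end{enumerate}
\end{lemma}

\begin{proof}
If $k(s-s')$ is the kernel of $\mu$, then $k_1(u)=uk(u)$ is a Schwartz function. The commutator has kernel $-k_1(s-s')\int_0^1F'(s'+\tau(s-s'))\,d\tau$, which proves (i).

For (ii), put $Q_\pm=(1+e^{\mp c\xi})^{-1}$. A family of type $\ep$ is $Q_\ep$ times a bounded family, if $c$ is small. It therefore suffices to consider
\[
Q_\ep FQ_{-\ep}=FQ_+Q_-+[Q_\ep,F]Q_{-\ep}.
\]
This is trace class and continuous in $F$, by (i) and because $Q_+Q_-\in\cS$.
\end{proof}

A \emph{word} $W$ is a finite product of operators $D_\alpha(\theta)$ and of at least one Schwartz function of $s$. Let $f$ be the product of its functions. Let $o^\pm$ be the limits at $\pm\infty$ of the product of its multipliers, and put $Q=o^+\Pi_++o^-\Pi_-$.

\begin{lemma}\label{lem:tr0}
The operator $W-fQ$ is trace class, and $\Tr_0W:=\Tr(W-fQ)$ is a continuous multilinear form in the functions. Moving a factor $D_\alpha(\theta)$ from one end of $W$ to the other does not change $\Tr_0W$. For $F\in\cS$,
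\begin{equation}\label{eq:anom}
\Tr_0(WF)-\Tr_0(FW)=C_Q\int fF'\,ds,
\end{equation}
where $C_Q$ depends only on $Q$. In particular, $\Tr_0$ is cyclic on words whose functions are even.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:D}(ii) and \ref{lem:tc}(i), the factors commute modulo trace class, and the product of the multipliers differs from $Q$ by a Schwartz function. This proves the first assertion.

Write $W=fQ+T$ with $T$ trace class. Then $[W,F]=f[Q,F]+[T,F]$, and Lemma~\ref{lem:tc}(i) gives \eqref{eq:anom}. Similarly $[W,D]=[f,D]Q+[T,D]$. In the Fourier variable, $[f,D]Q$ has a Schwartz kernel that vanishes on the diagonal, so its trace is zero.
\end{proof}

In this notation $Z_\gamma=\Tr_0(E(\ell_N)D_N\cdots E(\ell_1)D_1)$. It does not depend on which vertex is numbered first.

\section{The resolvent kernel after any number of diffractions}\label{sec:res}

\subsection{The wave carried by a geodesic}
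For complex $\zeta$ put $\be(\zeta)=(\cos\zeta,\sin\zeta)$ and $\be^\perp(\zeta)=(-\sin\zeta,\cos\zeta)$. Dot products are bilinear. Thus $\be\cdot\be=1$ and
\begin{equation}\label{eq:e}
\be(\phi+is)=\cosh s\;\be(\phi)+i\sinh s\;\be^\perp(\phi).
\end{equation}
Let $\gamma$ go from $y$ to $x$. Let $\phi'$ and $\phi$ be its directions at $y$ and at $x$, in oriented Euclidean coordinates near these points. A function $f(\zeta,\zeta')$, $2\pi$-periodic in each variable, is \emph{admissible} for $\gamma$ if it is holomorphic and of at most exponential growth for $(\operatorname{Re}\zeta,\operatorname{Re}\zeta')$ near $(\phi,\phi')$. We then set
\[
\pair\gamma f=\frac1{4\pi}\iint A_\gamma(s,s')\,f(\phi+is,\phi'+is')\,ds\,ds'.
\]
To interpret this, write $A_\gamma=E(\delta)A'_\gamma E(\delta)$ with $\delta>0$ small. The integral pairs the kernel of the contraction $A'_\gamma$ with a Schwartz function. It is therefore continuous under strong convergence of $A'_\gamma$ and convergence of $\phi,\phi'$.

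The terms in Theorem~\ref{thm:res} are the numbers $\pair\gamma1$. For a segment, $\pair\gamma1=K_0(\kappa|\gamma|)/2\pi$, where $K_0$ is the modified Bessel function. Since $\|E(\ell)1\|_{L^2}^2=2K_0(2\kappa\ell)$ and $\|D_j\|\le1$, we have, for all $\gamma$ and $\kappa\ge1$,
\begin{equation}\label{eq:basic}
|\pair\gamma1|\le Ce^{-\kappa|\gamma|}\big[\log(2+\ell_0^{-1})\log(2+\ell_N^{-1})\big]^{1/2}.
\end{equation}
In the same way, $|\pair\gamma f|\le Ce^{-\kappa|\gamma|}$ if $f$ is a trigonometric polynomial and $\ell_0,\ell_N$ are bounded below.

\begin{lemma}\label{lem:der}
Let $x$ and $y$ move smoothly, and let $\gamma$ follow them with its vertices fixed. Suppose that each $\theta_j$ is constant or non-geometric. Then, for admissible $f$,
\[
d\pair\gamma f=\kappa\,\big\langle\gamma,\ \big(\be(\zeta')\cdot dy-\be(\zeta)\cdot dx\big)f\big\rangle.
\]
\end{lemma}

\begin{proof}
We claim that, as operators on $\cS$,
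\begin{equation}\label{eq:dA}
dA_\gamma=\big(-\kappa\,\be(\phi+is)\cdot dx-i\,d\phi\,\partial_s\big)A_\gamma+A_\gamma\big(\kappa\,\be(\phi'+is)\cdot dy+i\,d\phi'\,\partial_s\big).
\end{equation}
For $N\ge1$, write $A_\gamma=E(\ell_N)ME(\ell_0)$. A variation of $\phi$ is added to $\theta_N$, and a variation of $\phi'$ is subtracted from $\theta_1$. By Lemma~\ref{lem:D}(iii), $dM=-i\,d\phi\,\partial_sM+i\,d\phi'\,M\partial_s$. Moreover
\begin{align*}
d\ell_N&=\be(\phi)\cdot dx, & \ell_N\,d\phi&=\be^\perp(\phi)\cdot dx,\\
d\ell_0&=-\be(\phi')\cdot dy, & \ell_0\,d\phi'&=-\be^\perp(\phi')\cdot dy.
\end{align*}
Now \eqref{eq:dA} follows from \eqref{eq:e} and $[\partial_s,E(\ell)]=-\kappa\ell\sinh s\,E(\ell)$. For $N=0$ it follows likewise from $\phi=\phi'$, $d\ell_0=\be(\phi)\cdot(dx-dy)$ and $\ell_0\,d\phi=\be^\perp(\phi)\cdot(dx-dy)$.

On the kernel $A_\gamma(s,s')$, the terms of \eqref{eq:dA} that contain $\partial_s$ act as $-i\,d\phi\,\partial_s-i\,d\phi'\,\partial_{s'}$. By holomorphy, the same operator gives the differential of $f(\phi+is,\phi'+is')$. Together they form total derivatives, which integrate to zero.
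\end{proof}

\subsection{Geodesics near a given geodesic}
Fix a geodesic $\gamma_0$ from $y_0$ to $x_0$, with vertices $p_1,\dots,p_N$. We straighten it, as with the slit rectangles of \cite{Hil2}. That is, we draw it as a straight path in the plane with its vertices marked. We identify neighbourhoods of $y_0$ and $x_0$ with discs about the two ends, respecting the orientation and the direction of $\gamma_0$.

For $y$ and $x$ in these discs, let $\ep',\ep''\in\{+,-,0\}$ be the sides of the line on which $y$ and $x$ respectively lie. Let $\ep_j$ be the side on which the chord $[y,x]$ passes $p_j$. Put $o_j^0=0$, $o_j'=o_j^{\ep'}$ and $o_j''=o_j^{\ep''}$. Let $\cN(\gamma_0;x,y)$ consist of the following geodesics of $X$:
\begin{itemize}
\item for each $i\le k$ with $o_1'\cdots o_{i-1}'\,o_{k+1}''\cdots o_N''=1$, the geodesic $\gamma_{ik}$ that goes straight from $y$ to $p_i$, follows $\gamma_0$ to $p_k$, and goes straight to $x$;
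\item the chord $[y,x]$, if $\prod_jo_j^{\ep_j}=1$.
\end{itemize}

These are all the geodesics from $y$ to $x$ near $\gamma_0$. Indeed, take a sequence of geodesics whose endpoints tend to $y_0,x_0$ and whose lengths are bounded above and away from zero. By Lemma~\ref{lem:count} and the Arzel\`a--Ascoli theorem, a subsequence has a fixed chain of saddle connections and converges uniformly. The limit is straight away from $\cP$, so it is a geodesic $\gamma_0$. A segment that passes ever closer to $p_j$ on side $\ep$ sweeps out a polar angle tending to $\ep\pi$. Hence each vertex skipped by the first or last leg is open on the side where it is passed, and developing along that leg gives the straightened picture. So the subsequence eventually lies in $\cN(\gamma_0;x,y)$.

It follows that a sum over geodesics, cut off to lengths in a compact subset of $(0,\infty)$, splits near $(x_0,y_0)$ into finitely many sums over disjoint sets $\cN(\gamma_0;x,y)$.

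\begin{lemma}\label{lem:cont}
As $(x,y)\to(x_0,y_0)$, the sum of $A'_\gamma$ over $\gamma\in\cN(\gamma_0;x,y)$ tends strongly to $A'_{\gamma_0}$.
\end{lemma}

\begin{proof}
We may assume that $N\ge1$ and take the limit with all the signs fixed. For $i\le k+1$, let $M_{ik}$ be $A'_{\gamma_0}$ with $D_j$ replaced by $o_j'$ for $j<i$ and by $o_j''$ for $j>k$. Put $V_i=M_{i+1,i}$ for $0\le i\le N$.

Let $i<k$. The angles of $\gamma_{ik}$ at $p_i$ and $p_k$ are $\theta_i-\ep'\tau'$ and $\theta_k-\ep''\tau''$, with $\tau',\tau''\downarrow0$. By Lemma~\ref{lem:D}(iv), the corresponding factors tend to $D_i-o_i'$ and $D_k-o_k''$. The limiting contribution of $\gamma_{ik}$ is thus
\[
M_{ik}-M_{i+1,k}-M_{i,k-1}+M_{i+1,k-1},
\]
and this expression vanishes if $\gamma_{ik}$ is absent. The sum over $i<k$ telescopes to
\[
M_{1N}-\sum_{i=1}^NM_{ii}+\sum_{i=1}^{N-1}V_i.
\]
The angle of $\gamma_{ii}$ is $\theta_i-\ep_i\tau$. It contributes $M_{ii}-V_i$ if $\ep_i=\ep'$, contributes $M_{ii}-V_{i-1}$ if $\ep_i=\ep''$, and contributes $M_{ii}$ if $\ep_i=0$.

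The signs $\ep',\ep_1,\dots,\ep_N,\ep''$ are those of an affine function at increasing points, so there are two cases. In the first, for some $0\le m\le N$ we have $\ep_j=\ep'$ for $j\le m$ and $\ep_j=\ep''$ for $j>m$. The $\gamma_{ii}$ then contribute $\sum M_{ii}-\sum_{1}^{N-1}V_i-V_m$, and the chord contributes $V_m$. In the second, $\ep_m=0$ for some $m$, with $\ep_j=\ep'$ for $j<m$ and $\ep_j=\ep''$ for $j>m$. The $\gamma_{ii}$ then contribute $\sum M_{ii}-\sum_1^{N-1}V_i$, and the chord is absent. In both cases the total is $M_{1N}=A'_{\gamma_0}$.
\end{proof}

\begin{corollary}\label{cor:lip}
Let $f$ be admissible for $\gamma_0$ and let $\rho$ be smooth. Take either $y=y_0$ or, if $\gamma_0$ is a loop, $y=x$. Then
\[
x\longmapsto\sum_{\gamma\in\cN(\gamma_0;x,y)}\rho(|\gamma|)\pair\gamma f
\]
is Lipschitz near $x_0$. Almost everywhere, its gradient is obtained term by term from Lemma~\ref{lem:der}.
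\end{corollary}

\begin{proof}
The sum is continuous, by Lemma~\ref{lem:cont} applied to each member of $\cN(\gamma_0;x,y)$. The signs $\ep',\ep'',\ep_j$ are signs of polynomials in $x$. Remove the zero sets of those polynomials that do not vanish identically. On the remaining set the signs are locally constant. Each angle is then either constant, or a small nonzero perturbation of some $\theta_j$ and hence non-geometric. Lemma~\ref{lem:der} applies and gives a bounded gradient. A continuous function with bounded gradient off a proper algebraic set is Lipschitz, as one sees by restricting it to lines.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:res}}
Take $\kappa_0\ge1$ from Lemma~\ref{lem:count}, and fix $y$. For a trigonometric polynomial $f$, the series $u_f(x)=\sum_\gamma\pair\gamma f$ converges absolutely and locally uniformly on $X^\circ\setminus\{y\}$.

Insert a cutoff $\rho(|\gamma|-T)$, where $\rho=1$ on $(-\infty,0]$ and $\rho=0$ on $[1,\infty)$. Apply Corollary~\ref{cor:lip} and let $T\to\infty$. We find that $u_f$ is continuous and that $\nabla u_f=-\kappa u_{\be(\zeta)f}$. Hence $u=u_1$ is smooth, and $(\Delta+\kappa^2)u=0$ on $X^\circ\setminus\{y\}$ because $\be\cdot\be=1$.

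Near $y$, the short segment contributes $K_0(\kappa|x-y|)/2\pi$. The same argument shows that the rest of the series is a smooth solution across $x=y$.

Near a cone point of angle $\alpha$, \eqref{eq:basic} gives $u=O(|\log r|^{1/2})$. The angular Fourier coefficients of $u$ are combinations of the Bessel functions $I_\nu(\kappa r)$ and $K_\nu(\kappa r)$, with $\nu=2\pi|k|/\alpha$. The bound excludes every $K_\nu$, including $K_0$. So $u$ is in $H^1$ near the cone point.

Therefore $u-G_\kappa(\cdot,y)$ lies in $H^1(X)$ and solves the homogeneous equation on $X^\circ$. Since $C_c^\infty(X^\circ)$ is dense in $H^1(X)$, it vanishes. \qed

\medskip
The proof also shows that
\begin{equation}\label{eq:g}
g_\kappa(x):=\lim_{x'\to x}\Big[G_\kappa(x',x)-\frac1{2\pi}K_0(\kappa|x'-x|)\Big]=\sum_{\text{loops }\gamma\text{ at }x}\pair\gamma1.
\end{equation}

\section{The contribution of a closed diffractive geodesic}\label{sec:sing}

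\subsection{A model trace}
Let $\ell_1,\dots,\ell_N>0$ have sum $L$, with indices taken modulo $N$. Let $\ep_j\in\{+,-,0\}$ be neither all $+$ nor all $-$, and let $n$ be the number of zeros among them.

Let $\mu_j$ be smooth multipliers whose derivatives of positive order decay exponentially. If $\ep_j\neq0$, assume that $\mu_j\to1$ as $\ep_j\xi\to+\infty$ and that $\mu_j\to0$ at the other end. If $\ep_j=0$, assume that $\mu_j\to0$ at both ends, and write its kernel as $a_j(s-s')$. Define
\[
O=\{\xi\in\RR^N:\ \xi_j=0\text{ if }\ep_j=0,\quad\ep_j\xi_j>0\text{ if }\ep_j\ne0\},
\]
with Lebesgue measure of dimension $N-n$ (a unit mass if $n=N$).

\begin{proposition}\label{prop:model}
The function $Z(\kappa)=\Tr(E(\ell_N)\mu_N\cdots E(\ell_1)\mu_1)$ is the Laplace transform of a tempered distribution of the form \eqref{eq:z}, with leading coefficient
\begin{equation}\label{eq:c}
c=(2\pi)^n\prod_{\ep_j=0}a_j(0)\int_O\prod_{j=1}^N\frac{e^{-(\xi_j-\xi_{j+1})^2/2\ell_j}}{\sqrt{2\pi\ell_j}}\,d\xi.
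\end{equation}
\end{proposition}

\begin{proof}
We first write $Z$ as a pairing with a homogeneous distribution. For $\ep_j\ne0$ and $\tau>0$, replace $\mu_j$ by
\[
\mu_j^\tau=\ep_j\mu_j'*\big(e^{-\tau|\xi|}\mathbf 1_{\ep_j\xi>0}\big).
\]
This family has type $\ep_j$ and tends pointwise to $\mu_j$. Its kernel, with $u=s-s'$, is
\[
\frac{a_j(u)}{2\pi(\tau+i\ep_ju)},\qquad a_j(u)=\ep_j\int e^{-iu\xi}\mu_j'(\xi)\,d\xi,\qquad a_j(0)=1.
\]
All the $a_j$ are real analytic Schwartz functions.

The modified product converges in trace norm as $\tau\to0$. If $n\ge1$, this is because it contains a fixed trace class factor $E(\ell_j)\mu_j$. If $n=0$, two consecutive multipliers have opposite types, and Lemma~\ref{lem:tc}(ii) applies. Put
\[
a(s)=\prod_ja_j(s_j-s_{j-1}),\qquad\Phi(s)=\sum_j\ell_j\cosh s_j.
\]
The modified trace is $\pair{H^\tau}{ae^{-\kappa\Phi}}$, where, for $\varphi\in\cS(\RR^N)$,
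\[
\pair{H^\tau}\varphi=(2\pi)^{n-N}\int_Oe^{-\tau\sum|\xi_j|}\,\hat\varphi(\xi_1-\xi_2,\dots,\xi_N-\xi_1)\,d\xi.
\]
On $O$ the coordinates are neither all positive nor all negative, so $|\xi|\le C\sum|\xi_j-\xi_{j+1}|$. Hence $H^\tau$ tends to the tempered distribution $H=H^0$, which is homogeneous of degree $n-N$. We obtain
\[
Y(\kappa):=e^{\kappa L}Z(\kappa)=\pair H{ae^{-\kappa(\Phi-L)}}.
\]
After the substitution $s\mapsto s/\sqrt\kappa$, the test function tends in $\cS$ to $a(0)e^{-\sum\ell_js_j^2/2}$. Therefore
\begin{equation}\label{eq:lim}
\kappa^{n/2}Y(\kappa)\to c\qquad(\kappa\to\infty).
\end{equation}

Next we use polar coordinates $s=\varrho\omega$. Away from the origin, $H=\varrho^{n-N}h(\omega)$ for a distribution $h$ on the unit sphere. If $\varphi(0)=0$, then
\[
\pair H\varphi=\Big\langle h,\int_0^\infty\varphi(\varrho\omega)\varrho^{n-1}d\varrho\Big\rangle.
\]
Indeed, cutting $\varphi$ off near the origin at scale $\tau$ changes each side by $O(\tau^{n+1})$.

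Write $\Phi(\varrho\omega)-L=\varrho^2q(\varrho,\omega)$. The function $q$ is analytic, positive, even in $\varrho$, and increasing for $\varrho\ge0$. Thus $v=\varrho\sqrt q$ has $\partial_\varrho v$ bounded below by a positive constant, and all its derivatives are polynomially bounded in terms of $v$. The inverse $\varrho(v,\omega)$ is therefore analytic on $\RR\times\mathbb S^{N-1}$, with polynomially bounded derivatives, and $\varrho/v$ is analytic and positive. It follows that
\[
f(v)=\big\langle h,\ (\varrho/v)^{n-1}\,\partial_v\varrho\ a(\varrho\omega)\big\rangle
\]
is real analytic on $\RR$ and polynomially bounded. The test function for $Y'$ vanishes at the origin, so
\[
-Y'(\kappa)=\int_0^\infty e^{-\kappa v^2}v^{n+1}f(v)\,dv.
\]
If $n=0$ then $f(0)=0$, since otherwise $Y$ would diverge logarithmically, contrary to \eqref{eq:lim}. Integrating in $\kappa$, we get in all cases
\[
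Y(\kappa)=Y(\infty)+\int_0^\infty e^{-\kappa v^2}v^{n-1}f(v)\,dv.
\]
Now put $t=L+v^2$. By \eqref{eq:lim}, we have $Y(\infty)=c$ if $n=0$. If $n\ge1$, we have $Y(\infty)=0$ and $f(0)\Gamma(n/2)=2c$. This gives \eqref{eq:z}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sing}}
A vertex that is open on both sides has $D_j=1$ and can be erased. If all vertices are of this kind, then $Z_\gamma=0$. Otherwise, let $\ep_j$ be the open side of each remaining vertex, with $\ep_j=0$ at the non-geometric ones.

In cases (a) and (b), Proposition~\ref{prop:model} applies with $\mu_j=D_j$, and $a_j(0)=S_{\alpha_j}(\theta_j)$ when $\ep_j=0$. Let $\beta_j$ be the value of $\beta$ at the $j$th vertex.

In case (a), the product of Gaussians in \eqref{eq:c} is $\prod_k(2\pi\Lambda_k)^{-1/2}$ times the joint density of the $\beta_j$ at the geometric vertices. This gives the stated formula.

In case (b), the law of the increments of $\beta$ is invariant under rotation of $\RR/L\ZZ$, so we may start the bridge at $p_1$. Put $\xi_j=\xi_1+\beta_j$. The product of Gaussians is $(2\pi L)^{-1/2}$ times the density of $(\beta_2,\dots,\beta_N)$. The allowed values of $\xi_1$ form an interval of length $(\min_{I_+}\beta-\max_{I_-}\beta)_+$, as required.

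In case (c) all the $\ep_j$ equal $\ep$. We use the identity
\begin{multline*}
E(\ell_N)D_N\cdots E(\ell_1)D_1=E(L)D_1\\
-\sum_{k=2}^NE(\ell_k+\dots+\ell_N)(1-D_k)E(\ell_{k-1})D_{k-1}\cdots E(\ell_1)D_1.
\end{multline*}
The trace of $E(L)(D_1-\Pi_\ep)$ is a multiple of $K_0(\kappa L)$, which is the Laplace transform of $(t^2-L^2)_+^{-1/2}$. It contributes only to the second term of \eqref{eq:z}. Proposition~\ref{prop:model} applies to each remaining product, with signs $(\ep,\dots,\ep,-\ep)$. By case (b) and the symmetry $\beta\mapsto-\beta$,
\[
-\sqrt{2\pi L}\,c_\gamma=\sum_{k=2}^N\EE\Big(\beta_k-\max_{j<k}\beta_j\Big)_+=\EE\Big(\max_j\beta_j-\beta_1\Big)=\EE\max_j\beta_j.
\]
This completes the proof. \qed

\section{The exact wave trace}\label{sec:trace}

\subsection{The diagonal as a divergence}
For a loop $\gamma$ at $x$, we measure $\phi$ and $\phi'$ in the same coordinates, and choose them so that $\psi=\phi-\phi'\in(-\pi,\pi]$. The loops with $\psi=0$ are the closed geodesics through $x$. Define
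\[
\bw(\zeta,\zeta')=-\frac{\be^\perp\big((\zeta+\zeta')/2\big)}{2\kappa\sin\big((\zeta-\zeta')/2\big)}.
\]
This function is admissible when $\psi\ne0$, and $\pair\gamma\bw$ is a complex tangent vector at $x$ that does not depend on the coordinates. Since $\kappa(\be(\zeta')-\be(\zeta))\cdot\bw=1$, Lemma~\ref{lem:der} with $y=x$ gives
\begin{equation}\label{eq:div}
\dv\pair\gamma\bw=\pair\gamma1.
\end{equation}

Let $B_\psi$ be the operator with kernel $B_\psi(s',s)=\big[4\pi\sin\frac12(\psi+i(s-s'))\big]^{-1}$. This kernel equals $S_{4\pi}(\pi+\psi+i(s-s'))$, so Lemma~\ref{lem:D}(iii) gives
\begin{equation}\label{eq:B}
B_\psi=\pm e^{\psi\xi}\,\Pi_\mp\qquad\text{for }0<\pm\psi\le\pi.
\end{equation}
For each sign of $\psi$, this family has type $-\sgn\psi$. It has both types if $|\psi|$ is bounded below. With $\bar\phi=(\phi+\phi')/2$, we find from \eqref{eq:e} that
\begin{equation}\label{eq:w}
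\pair\gamma\bw=-\frac1{4\kappa}\sum_\pm\big(\be^\perp(\bar\phi)\mp i\,\be(\bar\phi)\big)\Tr\big(e^{\pm s/2}A_\gamma e^{\pm s/2}B_\psi\big).
\end{equation}
Although $\bw$ has a pole, these vectors stay bounded as $\psi\to0$.

\begin{lemma}\label{lem:bound}
For $0<\delta<T$ there are $C,M,\eta>0$ such that
\[
|\pair\gamma\bw|\le C\kappa^Me^{-\kappa|\gamma|}\,r(x)^{-1+\eta}
\]
for all $\kappa\ge1$, all $x\in X^\circ$, and all loops $\gamma$ at $x$ with $\psi\ne0$ and $\delta\le|\gamma|\le T$.
\end{lemma}

\begin{proof}
We use the compact surface $\widehat X$ of Appendix~\ref{app}, in which segments of bounded length have bounded length.

If $N=0$, then $\psi$ is, up to sign, the rotation angle of the holonomy of $\gamma$. Only finitely many free homotopy classes of $\widehat X$ occur, so $|\psi|$ is bounded below. Then $|\bw|\le C\cosh s$ on $s=s'$, and the bound follows.

Let $N\ge1$. We first show that, for $|\psi|<\pi$,
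\begin{equation}\label{eq:theta1}
\theta_1=\theta_*+\tau\sgn\psi,\qquad0<\tau\le|\psi|,
\end{equation}
where $\theta_*$ lies in a finite set. Follow the last leg of $\gamma$ and then the first, from $p_N$ through $x$ to $p_1$. Complete this path in $\widehat X$ by arcs to the base points of the boundary circles. Only finitely many homotopy classes arise.

Developed in the plane, the two legs are sides of a triangle whose third side depends only on the class. Its angles $\tau'$ at $p_1$ and $\tau''$ at $p_N$ have sum $|\psi|$. The polar angle of the first leg at $p_1$ is $\omega'-\tau'\sgn\psi$, and that of the last leg at $p_N$ is $\omega''+\tau''\sgn\psi$. Here $\omega'$ and $\omega''$ are bounded and are determined modulo $2\pi$ by the class, so they take finitely many values. The saddle connections of $\gamma$ also lie in a finite set. This proves \eqref{eq:theta1}, with $\tau=\tau'$ if $N\ge2$ and $\tau=\tau'+\tau''$ if $N=1$.

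Put $F_\ell=e^{\pm s/2}E(\ell)$, and fix $0<\eta\le1/4$ with $2\eta\le\pi/\alpha_p$ for all $p$. For $\ell\le T$, each Schwartz seminorm of $F_\ell$ is at most $C\kappa^Me^{-\kappa\ell}\ell^{-1/2-\eta}$. For small $|\psi|$, \eqref{eq:theta1} and Lemma~\ref{lem:D}(iv) show that $D_1$ has type $\sgn\psi$, opposite to that of $B_\psi$. For the other $\psi$, the family $B_\psi$ has both types, and we write $D_1=D_1\Pi_++D_1\Pi_-$. In either case Lemma~\ref{lem:tc}(ii) bounds the trace norm:
\[
\|D_1F_{\ell_0}B_\psi\|_1\le C\kappa^Me^{-\kappa\ell_0}\ell_0^{-1/2-\eta}.
\]

If $N=1$, the remaining factor in \eqref{eq:w} has norm $\|F_{\ell_1}\|\le Ce^{-\kappa\ell_1}\ell_1^{-1/2}$. One of $\ell_0,\ell_1$ is at least $\delta/2$ and both are at least $r(x)$, so the lemma follows.

If $N\ge2$, we move a weight $e^{\pm2\eta s}$ through $D_N$ by Lemma~\ref{lem:D}(i). Since $\ell_{N-1}$ is bounded below, this gives
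\[
\|F_{\ell_N}D_NE(\ell_{N-1})\|\le Ce^{-\kappa(\ell_N+\ell_{N-1})}\ell_N^{-1/2+2\eta}.
\]
For the other factors we use $\|D_j\|\le1$ and $\|E(\ell)\|=e^{-\kappa\ell}$. As $\ell_0,\ell_N\ge r(x)$, the lemma follows.
\end{proof}

\subsection{The jump across a saddle connection}
Let $\gamma$ be a closed diffractive geodesic of length $L$, and let $x_0$ be an interior point of its $j$th leg. Starting $\gamma$ at $x_0$ gives a loop $\gamma_0$. For $x$ near $x_0$ and off this leg, let $J_{\gamma_0}(x)$ be the sum of $\pair{\tilde\gamma}\bw$ over the $\tilde\gamma\in\cN(\gamma_0;x,x)$ with $\psi\neq0$. Let $\nu_\ep$ be the unit normal to the leg that points out of side $\ep$.

\begin{lemma}\label{lem:jump}
The field $J_{\gamma_0}(x)$ has a limit $J^\ep$ as $x\to x_0$ from side $\ep$, and
\[
J^+\cdot\nu_++J^-\cdot\nu_-=\frac1{2\kappa}\Tr_0\big(E(\ell_N)D_N\cdots\cosh s\,E(\ell_j)D_j\cdots E(\ell_1)D_1\big).
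\]
\end{lemma}

\begin{proof}
Since $\psi(\gamma_0)=0$, all the signs that define $\cN(\gamma_0;x,x)$ equal $\ep$. The chord is present when $o_\gamma^\ep=1$. It has $\psi=0$, so it is omitted from $J_{\gamma_0}$.

Every other member has $\sgn\psi=-\ep$, and its first angle has the form $\theta-\ep\tau$ with $\theta$ fixed and $\tau\downarrow0$. Its first diffraction operator thus has type $-\ep$. By \eqref{eq:B}, $B_\psi$ has type $\ep$ and tends to $-\ep\Pi_\ep$. By Lemma~\ref{lem:tc}(ii), each operator in \eqref{eq:w} converges in trace norm.

By Lemma~\ref{lem:cont}, the limits of the operators $A_{\tilde\gamma}$ add up to $A_{\gamma_0}-o_\gamma^\ep E(L)$. Since $\nu_\ep=\ep\,\be^\perp(\phi)$, we obtain
\[
J^\ep\cdot\nu_\ep=\frac1{4\kappa}\sum_\pm\Tr\Big(e^{\pm s/2}\big(A_{\gamma_0}-o_\gamma^\ep E(L)\big)e^{\pm s/2}\,\Pi_\ep\Big).
\]
Adding the two sides and using $\Pi_++\Pi_-=1$ gives
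\[
\frac1{4\kappa}\sum_\pm\Tr_0\big(e^{\pm s/2}A_{\gamma_0}e^{\pm s/2}\big).
\]
In each of these two words, move the rightmost function to the left end. The errors \eqref{eq:anom} cancel, because $s\mapsto-s$ exchanges the functions of the two words. The leftmost functions become $e^{\pm s}E(\ell_j)$, whose sum is $2\cosh s\,E(\ell_j)$. All the functions are now even, and cyclicity finishes the proof.
\end{proof}

\subsection{The trace of the resolvent}
Put $R(\kappa)=\int_Xg_\kappa$, with $g_\kappa$ as in \eqref{eq:g}. Fix $T>0$ and a smooth function $\rho$ on $[0,\infty)$ that equals $1$ on $[0,T+1]$ and is supported in $[0,T+2)$.

\begin{proposition}\label{prop:R}
There is a constant $a_X$, independent of $T$, such that $R(\kappa)=R_T(\kappa)+O(e^{-\kappa T})$ as $\kappa\to+\infty$, where
\[
R_T(\kappa)=\frac{a_X}{\kappa^2}+\sum_\cC\rho(L_\cC)\frac{|\cC|}{2\pi}K_0(\kappa L_\cC)-\sum_\gamma\rho(|\gamma|)\frac{Z_\gamma'(\kappa)}{2\kappa m_\gamma}.
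\]
\end{proposition}

\begin{proof}
By \eqref{eq:basic} and Lemma~\ref{lem:count}, inserting $\rho(|\gamma|)$ in \eqref{eq:g} changes $R$ by $O(e^{-\kappa T})$. The regular closed geodesics then give the sum over cylinders. The other loops with $\psi=0$ are based on the union $\Sigma$ of the saddle connections of length at most $T+2$. This is a finite graph, so it has measure zero. It remains to integrate $\sum_{\psi\ne0}\rho(|\gamma|)\pair\gamma1$.

Consider the vector field
\[
J(x)=\sum_{\text{loops at }x,\ \psi\ne0}\rho(|\gamma|)\pair\gamma\bw.
\]
Let $\gamma_0$ be a loop of length at most $T+2$, based off $\Sigma$. Either $\psi\ne0$ for $\gamma_0$ and all nearby loops, or $\gamma_0$ and all nearby loops are regular closed geodesics. By Corollary~\ref{cor:lip}, $J$ is locally Lipschitz on $X^\circ\setminus\Sigma$. By \eqref{eq:div},
\[
\dv J=\sum_{\psi\ne0}\rho(|\gamma|)\pair\gamma1+\sum_{\psi\ne0}\rho'(|\gamma|)\,\nabla|\gamma|\cdot\pair\gamma\bw
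\]
almost everywhere. The number of terms is bounded uniformly in $x$, and $\big|\nabla|\gamma|\big|\le2$. By Lemma~\ref{lem:bound}, the last sum has integral $O(e^{-\kappa T})$.

We integrate $\dv J$ over $\{r(x)>r_0\}\setminus\Sigma$. On this set $J$ and $\dv J$ are bounded, by Lemma~\ref{lem:bound} and \eqref{eq:basic}. By Lemma~\ref{lem:jump}, $J$ has one-sided limits along $\Sigma$, away from the finitely many crossing points. We apply the divergence theorem to slightly shrunken components and use dominated convergence. The integral is the sum of the outward fluxes on the two sides of $\Sigma$ and the fluxes into the discs $r\le r_0$. We now let $r_0\to0$.

Along $\Sigma$, a loop $\gamma_0$ with $\psi\ne0$ gives a continuous part of $J$, and hence no net flux. The loops with $\psi=0$ and $N\ge1$ correspond to a closed diffractive geodesic $\gamma$ together with a point on its primitive geodesic. We integrate Lemma~\ref{lem:jump} along the primitive geodesic. Since $\ell_j\cosh s\,E(\ell_j)=-\partial_\kappa E(\ell_j)$, the result is $-Z'_\gamma(\kappa)/(2\kappa m_\gamma)$, and it carries the weight $\rho(|\gamma|)$.

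Finally we consider a cone point of angle $\alpha$. Fix a small $\delta>0$. By Lemma~\ref{lem:bound}, the loops of length at least $\delta$ have flux $O(r_0^\eta)$ through the circle $r=r_0$. For $r<\delta/2$, the shorter loops are exactly the loops of the infinite cone $C_\alpha$. These are the loop to the vertex and back, and the segments winding $k$ times with $0<|k|\alpha<\pi$. All have $\psi\neq0$.

On $C_\alpha$, the sum of $\pair\gamma\bw$ over these loops is smooth away from the vertex and decays exponentially. By \eqref{eq:div}, its flux into the disc tends to $\int_{C_\alpha}\sum\pair\gamma1$. This integral converges by \eqref{eq:basic}. Its integrand is a function of $\kappa r$, so it is a constant times $\kappa^{-2}$. Summing these constants over $\cP$ defines $a_X$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:trace}}
We use the known heat expansion (\cite{Che}; see \cite[Theorem~1]{Kok})
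\begin{equation}\label{eq:heat}
\Tr e^{-t\Delta}=\frac{|X|}{4\pi t}+\frac1{12}\sum_p\Big(\frac{2\pi}{\alpha_p}-\frac{\alpha_p}{2\pi}\Big)+o(1),\qquad t\downarrow0.
\end{equation}
It implies that $\sum_j(1+\lambda_j)^{-3}<\infty$. In particular, the difference of two resolvents is a product of Hilbert--Schmidt operators, and its trace is the integral of its kernel over the diagonal. For $\kappa,\kappa_1>\kappa_0$, \eqref{eq:g} therefore gives
\begin{equation}\label{eq:RR}
\sum_j\Big(\frac1{\lambda_j^2+\kappa^2}-\frac1{\lambda_j^2+\kappa_1^2}\Big)=-\frac{|X|}{2\pi}\log\frac\kappa{\kappa_1}+R(\kappa)-R(\kappa_1).
\end{equation}
The left side equals $\int_0^\infty(e^{-\kappa^2t}-e^{-\kappa_1^2t})\Tr e^{-t\Delta}\,dt$. Take $\kappa_1=2\kappa\to\infty$ and compare the terms of order $\kappa^{-2}$. This shows that $a_X$ is the constant term in \eqref{eq:heat}.

Now fix $\kappa_1$. For $\operatorname{Re}\kappa\ge1$ we have $|\lambda^2+\kappa^2|\ge\max(1,\lambda)$. So \eqref{eq:RR} extends $R$ to a polynomially bounded holomorphic function on this half-plane. By Theorem~\ref{thm:sing}, the same is true of $R_T$, which is the Laplace transform of
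\[
u_T(t)=a_Xt+\sum_\cC\rho(L_\cC)\frac{|\cC|}{2\pi}(t^2-L_\cC^2)_+^{-1/2}+\sum_\gamma\frac{\rho(|\gamma|)}{2m_\gamma}\int_0^t\tau z_\gamma(\tau)\,d\tau.
\]
The function $e^{\kappa T}(R-R_T)$ is of exponential type. It is polynomially bounded on $\operatorname{Re}\kappa=1$, and bounded on $[1,\infty)$ by Proposition~\ref{prop:R}. By the Phragm\'en--Lindel\"of principle in the two quadrants, it is polynomially bounded in the half-plane. By Cauchy's estimates, so is $e^{\kappa T}(R'-R_T')$ for $\operatorname{Re}\kappa\ge2$.

Differentiating \eqref{eq:RR} gives
\[
\sum_j\frac{2\kappa}{(\lambda_j^2+\kappa^2)^2}=\frac{|X|}{2\pi\kappa}-R_T'(\kappa)-\big(R'(\kappa)-R_T'(\kappa)\big).
\]
The left side is the Laplace transform of the tempered distribution $\sum_jt_+\sin(t\lambda_j)/\lambda_j$. By the Paley--Wiener--Schwartz theorem, the last term is the transform of a distribution supported in $[T,\infty)$. Hence
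\[
\Tr\frac{\sin(t\sqrt\Delta)}{\sqrt\Delta}=\frac{|X|}{2\pi t}+u_T(t)\qquad\text{on }(0,T).
\]
On this interval only lengths less than $T$ contribute, and $\rho=1$ at those lengths. Differentiating in $t$ gives \eqref{eq:trace} on $(0,T)$, and $T$ is arbitrary. \qed

\section{Inverse spectral consequences}\label{sec:inv}

By Theorem~\ref{thm:sing}, the terms of \eqref{eq:trace} with a given length $L$ add up to
\begin{equation}\label{eq:FL}
\partial_t\Big[(t-L)_+^{-1/2}F_L\big(\sqrt{t-L}\big)\Big],
\end{equation}
where $F_L(v)$ is real analytic on $\RR$. Each cylinder makes a positive contribution to $F_L(0)$. A closed diffractive geodesic contributes
\begin{equation}\label{eq:Fg}
\frac{L\,c_\gamma}{2m_\gamma\Gamma(n/2+1)}\,v^{n+1}+O(v^{n+2}).
\end{equation}
The distribution \eqref{eq:FL} vanishes for $t<L$. If it is smooth near $L$, then $F_L$ vanishes to infinite order at $0$, and hence identically.

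\subsection{Proof of Corollary~\ref{cor:sing}}
The preceding remark and the local finiteness of \eqref{eq:trace} prove (i) for the cosine trace. The half-wave trace is the boundary value of a holomorphic function, and its real part is the cosine trace. The two are therefore smooth, or analytic, near the same points.

For (ii), if some cylinder has length $L$, then $F_L(0)>0$. Otherwise every closed geodesic of length $L$ with $n=0$ falls under case (b) of Theorem~\ref{thm:sing}, and \eqref{eq:Fg} gives $F_L'(0)>0$.

For (iii), the functions $F_L$ of the two surfaces agree for every $L$. So the traces differ by $At^{-2}+B$ on $t\ne0$, for some constants $A,B$. Taking Fourier transforms, the measures $\sum_j(\delta_{\lambda_j}+\delta_{-\lambda_j})$ differ by a combination of $|\lambda|$, a polynomial and $\delta_0$. Both measures are discrete, so they agree away from $0$. Zero is a simple eigenvalue of both surfaces. \qed

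\subsection{Proof of Theorem~\ref{thm:compact}}
The universal cover of $X\in\mathcal M$ is CAT(0), so a locally minimizing path in it is the unique shortest path between its ends \cite[II.1, II.4, II.5]{BH}. Let $L_0$ be the least length of a closed geodesic, regular or diffractive.

Every saddle connection has length at least $L_0/2$, since going along it and back is a closed diffractive geodesic. Every noncontractible closed curve has length at least $L_0$, since the shortest curve in its free homotopy class is a closed geodesic.

We first show that $F_{L_0}\ne0$. This is clear if some cylinder has length $L_0$. Otherwise, by \eqref{eq:Fg}, it suffices to show that $c_\gamma>0$ for each closed diffractive geodesic $\gamma$ of length $L_0$. Such a $\gamma$ falls under case (a) or (b) of Theorem~\ref{thm:sing}.

If $\gamma$ is noncontractible, it is shortest in its class. Hence $\pi\le\theta_j\le\alpha_j-\pi$ for all $j$. Since $S_\alpha>0$ on $(\pi,\alpha-\pi)$, we get $c_\gamma>0$.

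If $\gamma$ is contractible, it lifts to a closed curve with at most two legs. By uniqueness of shortest paths, it is a saddle connection travelled back and forth. Then $c_\gamma$ is a positive multiple of $S_{\alpha_1}(0)S_{\alpha_2}(0)$. This is positive, because $S_\alpha(0)=-\alpha^{-1}\cot(\pi^2/\alpha)<0$ for $\alpha>2\pi$. The first assertion is proved.

Thus $L_0$ and $|X|$ are constant along an isospectral sequence. Every point with $r(x)\ge L_0/2$ is the centre of an embedded open Euclidean disc of radius $L_0/2$. Placing disjoint discs of this kind along a shortest path to $\cP$, we see that $r\le r_*$ on $X$, where $r_*$ depends only on $L_0$ and $|X|$.

The surface has a Delaunay triangulation \cite{BS}. This is a decomposition into Euclidean triangles with vertex set $\cP$, each inscribed in an immersed Euclidean disc with no cone point in its interior. The sides are at least $L_0/2$ and the circumradii are at most $r_*$. Such triangles form a compact family of nondegenerate triangles, of area at least $(L_0/2)^3/4r_*$. Their number is therefore bounded.

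Pass to a subsequence on which the gluing pattern is constant and the side lengths converge. The limiting triangles form an ESCS $X_\infty$, and the piecewise affine maps $X_\infty\to X_k$ have bi-Lipschitz constants tending to $1$. By the min-max principle, $X_\infty$ has the same spectrum. Its angles are at least $2\pi$, and we unmark the vertices of angle $2\pi$. Some cone point remains, since the Euler characteristic is negative by the Gauss--Bonnet formula. Hence $X_\infty\in\mathcal M$. \qed

\appendix

\section{Counting geodesics}\label{app}

Let $\widehat X$ be the compact surface obtained by replacing each cone point by its circle of directions. Choose a base point on each boundary circle, and a smooth metric that equals $dr^2+d\theta^2$ near the boundary.

A segment of length $\ell$ has length at most $C(1+\ell)$ in $\widehat X$. To see this, cut it into pieces of a small fixed length. Each piece either stays away from $\cP$ or lies in a conical neighbourhood. In the second case $\theta$ is monotone along it and varies by less than $\pi$.

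\begin{lemma}\label{lem:count}
There are finitely many saddle connections, closed diffractive geodesics and cylinders of length at most $T$. There are also $\kappa_0$ and $C$ such that, for all $x,y\in X^\circ$,
\[
\sum_{\gamma\text{ from }y\text{ to }x}e^{-\kappa_0|\gamma|}\le C.
\]
\end{lemma}

\begin{proof}
Consider the segments of length at most $T$ between two given points of $X$. At an end in $\cP$, join the segment to the base point by an arc of the boundary circle. The resulting paths have length at most $C(1+T)$ in $\widehat X$. The fundamental group of $\widehat X$ is finitely generated and acts cocompactly on the universal cover. Hence these paths lie in at most $Ce^{CT}$ homotopy classes, uniformly in the endpoints.

Through the developing map, the class determines the length of the segment and its initial direction modulo $2\pi$. This leaves at most $1+\max_p\alpha_p/2\pi$ possibilities. So there are at most $Ce^{CT}$ such segments.

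The lengths of saddle connections are bounded below. For large $\kappa_0$, the sum of $e^{-\kappa_0\ell}$ over all oriented saddle connections is therefore at most $1/2$. Summing over the first leg, the last leg and the chain between them gives the stated bound. Finiteness for closed diffractive geodesics follows too.

Finally, a cylinder has finite area, because the number of loops of length at most $T$ at a point is bounded. It cannot close up into a torus, since $\cP\ne\emptyset$. So it is bounded by a closed diffractive geodesic of the same length, and each of these bounds at most one cylinder on each side.
\end{proof}

\end{document}
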